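\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[width=6.6in]{geometry}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\C}{\mathcal{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Transitivity on walks in primitive permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Coprime subdegrees force a permutation group to be transitive on certain walks of length two. We study how far such transitivity can extend in a primitive group. Giudici and Xia asked whether $s$ is bounded for finite vertex-primitive $s$-arc-transitive digraphs other than directed cycles. We prove that it is. We also obtain the conjectured bound $s\leqslant 2$ for all classical groups of sufficiently large dimension. For a simple group of Lie type, we bound $s$ in terms of the rank alone, without assuming primitivity.
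\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a transitive permutation group on a finite set $\Omega$. An \textit{orbital} of $G$ is an orbit on $\Omega\times\Omega$, and it is \textit{nontrivial} if it is not the diagonal. A nontrivial orbital $\Delta$ is the arc set of a digraph on $\Omega$, whose valency is a \textit{subdegree} of $G$. An \textit{$s$-arc} of $\Delta$ is a sequence $(v_0,\ldots,v_s)$ with $(v_{i-1},v_i)\in\Delta$ for all $i$. When $G$ is primitive and not cyclic of prime order, each nontrivial orbital is connected and has valency at least $2$.

Suppose that $(\beta,\alpha)\in\Delta$ and $(\alpha,\gamma)\in\Gamma$, where the orbitals $\Delta$ and $\Gamma$ have coprime valencies. Then $G_\alpha=G_{\alpha\beta}G_{\alpha\gamma}$, so $G$ is transitive on the walks that take one step along $\Delta$ and then one along $\Gamma$. This is the mechanism behind Marie Weiss's theorem on coprime subdegrees (see \cite{Neumann}). Dolfi, Guralnick, Praeger and Spiga \cite{DGPS1,DGPS2} showed that a primitive group has at most two pairwise coprime nontrivial subdegrees. Chua, Giudici and Morgan \cite{CGM} found infinitely many groups of twisted wreath type that have two. These groups are transitive on suitable walks of length two, and it is natural to ask how long such walks can be.

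The basic case is that of a single orbital. Without primitivity, a group can be transitive on $s$-arcs for arbitrarily large $s$ \cite{Praeger89}, even if it is an alternating or symmetric group \cite{CLP}. Primitive examples are much rarer. Praeger \cite{Praeger90} asked in 1990 whether there are any with $s=2$, apart from directed cycles, and the first were found by Giudici, Li and Xia \cite{GLX1} in 2017. Giudici and Xia \cite{GX} then asked whether $s$ is bounded, and reduced the question to almost simple groups. The bound is conjectured to be $2$. This has been proved for linear groups \cite{GLX2}, alternating groups \cite{PWY,CCGLPX}, symplectic groups \cite{CGP2} and several families of exceptional groups \cite{CGP1,YC}. To our knowledge no bound was known in general, and in particular none for the unitary and orthogonal groups. Our main result answers the question.

\begin{theorem}\label{main}
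There is an absolute constant $c$ with the following property. If a finite primitive permutation group, not cyclic of prime order, is transitive on the $s$-arcs of a nontrivial orbital, then $s\leqslant c$.
\end{theorem}

We deduce this from two further theorems. The first confirms the conjectured bound in large rank.

\begin{theorem}\label{large}
There is a constant $n_0$ with the following property. If an almost simple primitive group, whose socle is a classical group of dimension at least $n_0$, is transitive on the $s$-arcs of a nontrivial orbital, then $s\leqslant 2$.
\end{theorem}

The second holds for arbitrary transitive actions, and is independent of the valency. By the \textit{rank} of a group of Lie type we mean the rank of the ambient algebraic group.

\begin{theorem}\label{bounded}
There is a function $\psi$ with the following property. If a finite simple group of Lie type of rank $\rho$ is transitive on the $s$-arcs of a connected orbital of valency at least $2$, then $s\leqslant \psi(\rho)$.
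\end{theorem}

Theorem \ref{main} also limits the transitivity that comes from coprime subdegrees.

\begin{corollary}\label{periodic}
Let $G$ be as in Theorem \ref{main}, and let $\Delta_1,\ldots,\Delta_t$ be nontrivial orbitals. Then $G$ is not transitive on the walks whose steps run $c+1$ times through $\Delta_1,\ldots,\Delta_t$. In particular, if $\Delta$ and $\Gamma$ have coprime valencies, then $G$ is transitive on the walks alternating between $\Delta$ and $\Gamma$ of length $2$, but not on those of length $2c+2$.
\end{corollary}

We do not compute $c$, $n_0$ or $\psi$, and we do not prove that one can take $c=2$. Our results reduce that conjecture to the sporadic groups and the groups of Lie type of bounded rank. The proofs depend on the Classification of Finite Simple Groups.

Section \ref{walks} recalls the factorisations that arise from $s$-arcs. In Sections \ref{simple} and \ref{factors} we use them, together with the fact that the cube of the valency divides the order of a point stabiliser when $s\geqslant 3$, to exclude most stabilisers with a large composition factor. In Section \ref{boundedrank} we prove Theorem \ref{bounded} by studying the matrix algebras spanned by stabilisers of arcs. Theorem \ref{large} is proved in Section \ref{classical}, and the remaining statements in Section \ref{final}.

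\section{Walks and factorisations}\label{walks}

From now on $G$ is a transitive permutation group on a finite set, $\Delta$ is a connected orbital of valency $k\geqslant 2$, and $G$ is transitive on the $s$-arcs of $\Delta$, where $s\geqslant 1$. Fix $(v_0,v_1)\in\Delta$ and $g\in G$ with $v_0^g=v_1$, and put $v_i=v_0^{g^i}$ for all integers $i$. Let $G_{[i,j]}$ be the pointwise stabiliser of $v_i,\ldots,v_j$, so that $G_{[i,j]}^g=G_{[i+1,j+1]}$. We write
\[ H=G_{v_0},\qquad A=G_{[-1,0]},\qquad B=G_{[0,1]}. \]
Connectedness gives $G=\langle H,g\rangle$. The factorisations and the statements about normal subgroups in this section are standard in the subject; see \cite{GX,GLX2}.

\begin{lemma}\label{fact}
Let $i\leqslant i'\leqslant j'\leqslant j$ with $j-i\leqslant s$. Then $|G_{[i,j]}|=|H|/k^{j-i}$ and $G_{[i',j']}=G_{[i,j']}G_{[i',j]}$. In particular $k^s$ divides $|H|$, and $H=AB$ if $s\geqslant 2$.
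\end{lemma}

\begin{proof}
The group $H$ is transitive on the $k^{j-i}$ arcs of length $j-i$ that start at $v_0$, which gives the order. The two factors intersect in $G_{[i,j]}$, so the factorisation follows by comparing orders.
\end{proof}

\begin{lemma}\label{generate}
We have $G=\langle G_{[0,j]},g\rangle$ for $0\leqslant j\leqslant s-1$. Every transitive normal subgroup of $G$ is transitive on $(s-1)$-arcs.
\end{lemma}

\begin{proof}
For $j\leqslant s-2$ we have $G_{[0,j]}=G_{[-1,j]}G_{[0,j+1]}\leqslant\langle G_{[0,j+1]},g\rangle$, and the first claim follows by induction. If $N$ is transitive and normal, we may choose $g\in N$. Then $G=NG_{[0,s-1]}$, as required.
\end{proof}

\begin{lemma}\label{unique}
Let $M\neq 1$ be a subgroup of $H$ that is isomorphic to no other subgroup of $H$. Then $M$ lies in neither $A$ nor $B$. This applies to the last term $H^{(\infty)}$ of the derived series of $H$, if it is nontrivial.
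\end{lemma}

\begin{proof}
If $M$ lies in $B\leqslant H^g$ or in $A\leqslant H^{g^{-1}}$, then $M=M^g$. So $M$ is normal in $\langle H,g\rangle=G$, which is impossible since $M$ fixes a point.
\end{proof}

\begin{lemma}\label{indep}
Suppose that a group $Y=KK'$ acts on a set, and that $K$ fixes $x$ and $K'$ fixes $y$. Then the pairs $(x^h,y)$ with $h\in Y$ all lie in one $Y$-orbit. In particular, $K$ and $K'$ do not lie in conjugate proper subgroups of $Y$.
\end{lemma}

\begin{proof}
If $h=uu'$ with $u\in K$ and $u'\in K'$, then $(x^h,y)=(x,y)^{u'}$.
\end{proof}

If $s\geqslant 2$ then $\Delta$ is not self-paired, since otherwise some $2$-arcs would return to their starting point and some would not. We will also often use the following fact: if $Y$ is subnormal in a group $K$ and $K'\leqslant K$, then $|Y:Y\cap K'|$ divides $|K:K'|$.

\section{Results about simple groups of Lie type}\label{simple}

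We write $\pi(X)$ for the set of primes dividing $|X|$, and $\nu_r$ for the $r$-adic valuation. Throughout, $q=p^f$ with $p$ prime. By Zsigmondy's theorem, $p^e-1$ has a primitive prime divisor for each $e\geqslant 2$, unless $p^e=64$, or $e=2$ and $p$ is a Mersenne prime. Such a divisor is congruent to $1$ modulo $e$. We will use the following consequences of this theorem and the order formulae.
\begin{itemize}
\item If $r$ is an odd prime dividing $p^e-1$, then $\nu_r(p^e-1)\geqslant 1+\nu_r(e)$.
\item If $X$ is simple of Lie type, then $\nu_r(|\Out(X)|)\leqslant\nu_r(|X|)$ for all $r\in\pi(X)$, and some odd $r\in\pi(X)$ does not divide $|\Out(X)|$.
\item $\nu_r(t!)<t/(r-1)$.
\end{itemize}

The next result is due to Liebeck, Praeger and Saxl \cite[Corollary 5 and Table 10.7]{LPS2}. It was applied to arc-transitive digraphs in \cite{GLX2}.

\begin{lemma}\label{LPS}
Let $K$ be a proper subgroup of a simple group $X$ of Lie type, with $\pi(K)=\pi(X)$. Then either $(X,K)$ belongs to an explicit finite list or, up to an automorphism of $X$, one of the following holds for some even $a$:
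\begin{enumerate}
\item $X=\PSp_{2a}(q)$ with $q$ even, or $X=\Omega_{2a+1}(q)$ with $q$ odd, and $K^{(\infty)}=\Omega^-_{2a}(q)$;
\item $X=\mathrm{P}\Omega^+_{2a}(q)$ and $K^{(\infty)}=\Omega_{2a-1}(q)$.
\end{enumerate}
\end{lemma}

Here (1) includes $\PSp_4(q)\cong\Omega_5(q)$. The index $|X:K|$ is divisible by $q^a(q^a-1)/2$ in (1), and by $(q^a-1)/(2,q-1)$ in (2). So in both cases there is an odd prime $r$, not dividing $|\Out(X)|$, such that
\begin{equation}\label{half}
\nu_r(|X:K|)\geqslant\tfrac12\nu_r(|X|)>0.
\end{equation}
Indeed, we take $r$ to be a primitive prime divisor of $p^{fa}-1$ when there is one. Otherwise we take $r=7$ if $q^a=64$, and $r=p$ if $q^a=p^2$.

\begin{lemma}\label{cube}
If $K$ is a proper subgroup of a simple group $X$ of Lie type, then $|X:K|^3$ does not divide $|\Aut(X)|$.
\end{lemma}

\begin{proof}
If $r\in\pi(X)\setminus\pi(K)$, then $3\nu_r(|X:K|)=3\nu_r(|X|)>\nu_r(|\Aut(X)|)$. In cases (1) and (2) of Lemma \ref{LPS} we use \eqref{half}. The pairs in the finite list are settled by comparing orders. For example, $S_8$ has index $36$ in $\Sp_6(2)$, and $3^6$ does not divide $|\Sp_6(2)|$.
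\end{proof}

\begin{lemma}\label{orders}
There is a constant $m_0$ such that the following holds for $m\geqslant m_0$. Let $I$ be $\GL_m(F)$, or the isometry group of a nondegenerate unitary, symplectic or orthogonal space of dimension $m$ over a finite field $F$. Let $X$ be the nonabelian composition factor of $I$, and let $r\in\pi(X)$.
\begin{enumerate}
\item $\nu_r(|I|^t\,t!\,|\Aut(F)|)<3t\,\nu_r(|X|)$ for all $t\geqslant 1$.
\item Let $J$ be a prime or a divisor of $2|I|$, or let $I=\OO^+_m(q)$ and $J=|\OO^-_m(q)|$. Then $\nu_r(J\,|I|\,|\Aut(F)|)<3\nu_r(|X|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\nu=\nu_r(|X|)$. Suppose first that $r$ divides $2p(|F|^2-1)$. If $r\neq p$, put $w=\nu_r(|F|^2-1)$. Then $\nu\geqslant(m/4-3)w$, while $\nu_r(|I|/|X|)\leqslant 2w+3$ and $\nu_r(|\Aut(F)|)\leqslant w$. If $r=p$, then $\nu\geqslant fm^2/8$. So for large $m$ we have
\[ \nu\geqslant 10\quad\text{and}\quad\nu_r(|I|\,|\Aut(F)|)\leqslant 1.1\,\nu. \]
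For all other $r$ we have $r\geqslant 5$, $\nu_r(|I|)=\nu$ and $\nu_r(|\Aut(F)|)<\nu$. These estimates give (1), and also (2) except for the last choice of $J$.

In that case let $m=2a$, so that $J=|I|(q^a+1)/(q^a-1)$. We may assume that $r$ divides $q^a+1$. If $r$ divides $q^2-1$, then $\nu_r(q^a+1)\leqslant w+\nu_r(a)\leqslant 0.1\,\nu$ for large $m$, which suffices. Otherwise let $d$ be least such that $r$ divides $q^d+1$, and put $u=\nu_r(q^d+1)$. Then $a=dj$ with $j$ odd, and $j\geqslant 3$ because $r\in\pi(X)$. Since $r\geqslant 5$ we have $\nu_r(j)\leqslant j-3$. Hence
\[ \nu_r(q^a+1)+\nu_r(f)\leqslant (u+j-3)+(u-1)<(j-1)u\leqslant\nu, \]
and (2) follows.
\end{proof}

We enlarge $m_0$ so that $m_0>8$ and no classical group of dimension at least $m_0$ occurs in the finite list of Lemma \ref{LPS}.

\section{Stabilisers with large composition factors}\label{factors}

We keep the notation of Section \ref{walks}.

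\begin{lemma}\label{alt}
Let $t$ be sufficiently large, and suppose that $H$ has a homomorphism onto $A_t$ or $S_t$ whose kernel does not involve $A_{t-5}$. If $s\geqslant 3$, then the images of $A$, $B$ and $A\cap B$ all contain $A_t$.
\end{lemma}

\begin{proof}
Let $Y=Y_1Y_2\leqslant H$ with $Y_1\cong Y_2$, and suppose that the image of $Y$ contains $A_t$. We claim that the images of $Y_1$ and $Y_2$ both contain $A_t$. For $u\geqslant t-5$, one image has a composition factor $A_u$ if and only if the other does. So we may suppose that neither contains $A_t$. By \cite[Theorem D]{LPS1}, one image then lies between $A_u$ and $S_u\times S_{t-u}$ for some $u\geqslant t-5$, and the other is transitive. The transitive one has a composition factor $A_u$, so it has index at most $2t^5$ in $S_t$. For large $t$ this forces it to contain $A_t$ \cite[Section 5.2]{DM}, a contradiction.

Now apply the claim to $H=AB$, and then to $B=G_{[-1,1]}G_{[0,2]}$, noting that $G_{[-1,1]}=A\cap B$.
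\end{proof}

\begin{lemma}\label{transitive}
Let $M$ be a normal subgroup of $H$ that is a central product of $t\geqslant 1$ quasisimple groups, each with central quotient $X$. Suppose that $H$ induces on these components a transitive group containing $A_t$, with kernel $D$, and that $D/M$ is soluble. Suppose also that
\begin{enumerate}
\item[(a)] $|X:K|^{3t}$ does not divide $|H|$ for any proper subgroup $K$ of $X$;
\item[(b)] either $t=1$, or $|X|^{3t}$ does not divide $|H|^2$.
\end{enumerate}
Then $s\leqslant 2$.
\end{lemma}

\begin{proof}
Suppose that $s\geqslant 3$, so that $k^3$ divides $|H|$. If $A$ and $B$ preserved proper nonempty sets $\Sigma$ and $\Sigma'$ of components, then $|\Sigma^h\cap\Sigma'|$ would be independent of $h\in H$ by Lemma \ref{indep}, which is false. So one of $A$ and $B$, say $Y$, is transitive on the components.

Let $S$ be the image of $Y\cap M$ in $M/Z(M)=X^t$. Its index divides $k$, and its $t$ projections all have the same order. By (a) they are surjective. Thus $S$ is a product of $t/d$ diagonal subgroups for some divisor $d$ of $t$. If $d\geqslant 2$, then $|X|^t$ divides $k^2$, contrary to (b). So $S=X^t$, and $M\leqslant Y$ because $M$ is perfect.

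To contradict Lemma \ref{unique}, we show that any subgroup $N\cong M$ of $H$ equals $M$. The components of $N$ that lie in $D$ lie in $M$. Let $N_0$ be the product of the other components, say $j$ in number. Then $N_0$ permutes the $t$ components of $M$ with central kernel. If it has $o$ orbits, then the order of the induced group has $2$-adic valuation at least $2j$ and at most $t-o$. Hence $o\leqslant t-2j$.

Each of the $t-j$ components of $N$ in $M$ projects onto a nonempty set of factors of $X^t$, and trivially on the rest. These sets are $N_0$-invariant, and they are disjoint because the components commute. So $t-j\leqslant o\leqslant t-2j$. Thus $j=0$ and $N=M$.
\end{proof}

\begin{corollary}\label{AS}
If $H$ is almost simple with socle of Lie type, then $s\leqslant 2$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{transitive} with $t=1$, using Lemma \ref{cube}.
\end{proof}

A more precise result on almost simple stabilisers is given in \cite{GLX2}.

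\begin{lemma}\label{normal}
Suppose that $s\geqslant 3$. Let $Y$ be a quasisimple normal subgroup of $H$ such that $X=Y/Z(Y)$ is classical of dimension at least $m_0$, and $\nu_r(|H|)<3\nu_r(|X|)$ for all $r\in\pi(X)$. If $H=KK'$, and both $|Y:Y\cap K|$ and $|Y:Y\cap K'|$ divide $k$, then $Y\leqslant K$ or $Y\leqslant K'$.
\end{lemma}

\begin{proof}
Suppose not. Then the images of $Y\cap K$ and $Y\cap K'$ in $X$ are proper. For $r\in\pi(X)$ we have $3\nu_r(k)\leqslant\nu_r(|H|)<3\nu_r(|X|)$, so both images have order divisible by $r$. Hence both are as in (1) or (2) of Lemma \ref{LPS}.

In case (1) their perfect residuals are conjugate in $X$. So $K$ and $K'$ lie in conjugate proper subgroups of $H$, contrary to Lemma \ref{indep}. In case (2) each image fixes a unique nonsingular point of the natural module for $X$. These points $x$ and $y$ are fixed by $K$ and $K'$ respectively. Some $X$-images of $x$ are perpendicular to $y$ and some are not, which again contradicts Lemma \ref{indep}.
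\end{proof}

\section{When the rank is bounded}\label{boundedrank}

Let $\mathbf{G}$ be a simple adjoint algebraic group over an algebraically closed field. Larsen and Pink \cite[Theorem 0.5]{LP} construct a $\mathbf{G}$-module $V$, whose dimension $d$ depends only on the root system, with the following property.
\begin{quote}
If $L<\mathbf{G}$ is finite and every $L$-invariant subspace of $V$ is $\mathbf{G}$-invariant, then $(\mathbf{G}^\sigma)'\leqslant L\leqslant\mathbf{G}^\sigma$ for a Frobenius map $\sigma$ such that $(\mathbf{G}^\sigma)'$ is simple.
\end{quote}
Conversely, if $(\mathbf{G}^\sigma)'$ is sufficiently large in terms of the root system, then all its invariant subspaces on $V$ are $\mathbf{G}$-invariant. This is because stabilisers of subspaces form a constructible family of algebraic subgroups, and a proper member of such a family cannot contain $(\mathbf{G}^\sigma)'$ once this group is large \cite[Section 3]{LP}.

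\begin{proof}[Proof of Theorem \ref{bounded}]
Let $G$ be simple of Lie type of rank $\rho$. Since $2^s\leqslant|G|$, we may assume that $|G|$ is large in terms of $\rho$. Write $G=(\mathbf{G}^\sigma)'$, and take $V$ and $d$ as above. For $0\leqslant j\leqslant s$, let $\mathcal{A}_j$ be the subalgebra of $\mathrm{End}(V)$ spanned by $G_{[0,j]}$. Then
\[ \mathcal{A}_0\supseteq\mathcal{A}_1\supseteq\cdots\supseteq\mathcal{A}_s\neq 0. \]
If every inclusion is strict, then $s<d^2$.

Suppose instead that $\mathcal{A}_j=\mathcal{A}_{j+1}$ for some $j\leqslant s-1$. Since $G_{[0,j+1]}\leqslant G_{[0,j]}^g$, we have $\mathcal{A}_j\subseteq\mathcal{A}_j^g$, and equality holds by dimension. So $\mathcal{A}_j$ is normalised by $\langle G_{[0,j]},g\rangle$, which is $G$ by Lemma \ref{generate}. The elements of $G$ whose images lie in $\mathcal{A}_j$ therefore form a normal subgroup. It contains $G_{[0,j]}$, which has order at least $k$, so it is $G$.

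Hence $H$ and $G$ span the same algebra, and every $H$-invariant subspace of $V$ is $\mathbf{G}$-invariant. By the theorem of Larsen and Pink, $H$ is almost simple with socle of Lie type. Corollary \ref{AS} now gives $s\leqslant 2$.
\end{proof}

\section{The classical case}\label{classical}

In this section we prove Theorem \ref{large}. For linear groups it is contained in \cite{GLX2}. So let $G$ be primitive, with unitary, symplectic or orthogonal socle $T$. Let $V$ be the natural module, of dimension $n$ over the field $F$, which is $\mathbb{F}_{q^2}$ in the unitary case and $\mathbb{F}_q$ otherwise. We assume throughout that $n$ is sufficiently large in terms of $m_0$, and we suppose for a contradiction that $s\geqslant 3$.

The group $G$ is induced by semilinear similarities of $V$. By Aschbacher's theorem \cite{Asch}, the maximal subgroup $H$ either belongs to one of the geometric classes $\C_1,\ldots,\C_8$ or is almost simple and absolutely irreducible. We take the list of types, and their structure and orders, from \cite[Chapters 3 and 4]{KL}. Between them, the following seven lemmas exclude every type.

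\begin{lemma}
The group $H$ is not the stabiliser of a totally singular subspace.
\end{lemma}

\begin{proof}
Otherwise the points $v_i$ are totally singular subspaces $U_i$ of some dimension $m$, and $H$ induces at least $\mathrm{SL}(U_0)$ on $U_0$. The subspaces $U_0\cap U_{-1}$ and $U_0\cap U_1$ have equal dimension, and are fixed by $A$ and $B$ respectively. By Lemma \ref{indep} they cannot be proper and nonzero, so they are zero. The same argument shows that the subspaces $U_0\cap U_{\pm1}^\perp$ are both zero or both equal to $U_0$.

In the first case $U_0$ and $U_1$ are opposite. Opposite pairs form a single orbital, so $\Delta$ is self-paired, a contradiction. In the second case $U_{-1}$ and $U_1$ map to totally singular $m$-spaces $W$ and $W'$ of $U_0^\perp/U_0$, a space of dimension at least $n/2$. Then $\dim(W^h\cap W')$ is not constant for $h\in H$, contrary to Lemma \ref{indep}.
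\end{proof}

\begin{table}[ht]
\caption{Types with a large normal component}\label{types}
\begin{center}
\begin{tabular}{|c|l|c|}
\hline
Class & Type of $H$ & $J$\\
\hline\hline
$\C_1$ & $I\perp I_2$ & $|I_2|$\\
$\C_1$ & $I=\Sp_{n-2}(q)$, fixing a nonsingular point, $q$ even & $2$\\
\hline
$\C_2$ & $I.2$ with $I=\GL_{n/2}(F)$ & $2$\\
$\C_2$, $\C_7$ & two isomorphic factors $I$, not interchanged by $H$ & $|I|$\\
\hline
$\C_3$ & $I$ of dimension at least $m_0$ over an extension field & $1$\\
\hline
$\C_4$ & $I\otimes I_2$ & $|I_2|$\\
\hline
$\C_5$ & $I$ defined over a subfield of prime index $b$ & $b$\\
\hline
$\C_8$ & $I=\OO_n^{\pm}(q)$, $q$ even & $1$\\
\hline
\end{tabular}
\end{center}
\end{table}

\begin{lemma}
The group $H$ is not of any type in Table \ref{types}.
\end{lemma}

\begin{proof}
Where there are two factors $I$ and $I_2$, we label them so that either $|I_2|$ divides $2|I|$, or $I=\OO_m^+(q)$ and $I_2=\OO_m^-(q)$. In every row $I$ then has dimension at least $m_0$ over its field $F_I$, and $|H|$ divides $J\,|I|\,|\Aut(F_I)|$. Let $Y$ be the normal component of $H$ arising from $I$, and put $X=Y/Z(Y)$. By Lemmas \ref{orders}(2) and \ref{normal}, $Y$ lies in $A$ or in $B$.

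Except in the fourth row, each composition factor of $H/Y$ is abelian, or has order less than $5|X|$ and is not isomorphic to $X$. So $H/Y$ does not involve $X$. Hence no other subgroup of $H$ is isomorphic to $Y$, and Lemma \ref{unique} gives a contradiction.

In the fourth row $H^{(\infty)}=Y_1Y_2$, and each $Y_i$ lies in $A$ or in $B$. By Lemma \ref{unique} we may label them so that $Y_1$ lies in $A$ but not $B$, and $Y_2$ lies in $B$ but not $A$. Then
\[ A\cap B\cap Y_1Y_2=(Y_1\cap B)(Y_2\cap A), \]
so $A\cap B$ does not involve $X$. Neither does its conjugate $K=G_{[-2,0]}$. Now $H=KB$ by Lemma \ref{fact}, and $|Y_1:Y_1\cap K|$ divides $|A:K|=k$. As $Y_1$ lies in neither $K$ nor $B$, this contradicts Lemma \ref{normal}.
\end{proof}

The remaining subgroups in $\C_2$ and $\C_7$ preserve an orthogonal or tensor decomposition of $V$ into $t\geqslant 2$ spaces of dimension $m$. On these spaces they induce a transitive group containing $A_t$.

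\begin{lemma}
Such a subgroup $H$ lies neither in $\C_7$, nor in $\C_2$ with $m\geqslant m_0$.
\end{lemma}

\begin{proof}
We verify (a) and (b) of Lemma \ref{transitive}. In $\C_7$ we have $X^t\leqslant H\leqslant\Aut(X)\wr S_t$ with $X$ simple of Lie type. Given $K<X$, Lemma \ref{cube} provides a prime $r$ with $3\nu_r(|X:K|)\geqslant\nu_r(|\Aut(X)|)+1$. Since $\nu_r(t!)<t$, this gives (a). For (b), take an odd prime $r\in\pi(X)$ not dividing $|\Out(X)|$. Then
\begin{equation}\label{threehalves}
\nu_r(|H|)<t\,\nu_r(|X|)+t/2\leqslant\tfrac32\,t\,\nu_r(|X|).
\end{equation}

In $\C_2$, the order of $H$ divides $|I|^t\,t!\,|\Aut(F)|$, where $I$ is the isometry group of a summand. Let $X$ be its nonabelian composition factor. Inequality \eqref{threehalves} holds for every odd $r\in\pi(X)$ not dividing $|\Aut(F)|\,|I|/|X|$. Zsigmondy's theorem provides such a prime, which gives (b). If $\pi(K)\neq\pi(X)$, then (a) follows from Lemma \ref{orders}(1). Otherwise it follows from \eqref{half} and \eqref{threehalves}, applied to a primitive prime divisor of $p^{fa}-1$.
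\end{proof}

The final step of the next proof is in the spirit of an argument in \cite{DGPS1} about factorisations by two vector stabilisers.

\begin{lemma}
The group $H$ does not stabilise a decomposition $V=V_1\perp\cdots\perp V_t$ into isometric summands of dimension $m<m_0$.
\end{lemma}

\begin{proof}
Suppose that it does. The points $v_i$ are then decompositions of this kind, and $t$ is large in terms of $m$. The isometry group of a summand is nontrivial and irreducible, because the exceptions $\OO_2^+(2)$ and $\OO_2^+(3)$ do not give maximal subgroups. We replace subgroups of $G$ by their preimages in $\Gamma\mathrm{L}(V)$.

By Lemma \ref{alt}, each of $A$, $B$ and $C=A\cap B$ induces at least $A_t$ on the summands of $v_0$. Let $H_*$, $A_*$, $B_*$ and $C_*$ be the stabilisers of $V_1$ in these groups and in $H$. All four have index $t$, so $H_*=A_*B_*$.

Since $A=B^{g^{-1}}$, the group $A$ also induces at least $A_t$ on the summands of $v_{-1}$. Neither of its two actions has a kernel involving $A_t$. So the kernels are equal and the actions are equivalent. Thus $A_*$ fixes a summand $V^-$ of $v_{-1}$. We have $V^-\neq V_1$, since otherwise the transitivity of $A$ on summands would give $v_{-1}=v_0$. Similarly $B_*$ fixes a summand $V^+\neq V_1$ of $v_1$. Let $W^-$ and $W^+$ be the projections of $V^-$ and $V^+$ to $V_2\perp\cdots\perp V_t$. They are nonzero, and are invariant under $A_*$ and $B_*$ respectively.

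Let $R$ be a minimal subgroup of $C_*$ inducing $A_{t-1}$ on $V_2,\ldots,V_t$. Every nontrivial quotient of $R$ maps onto $A_{t-1}$. Hence $R$ consists of isometries, and acts trivially on the $m$-dimensional spaces $V^{\pm}$. So $R$ fixes $W^-$ and $W^+$ pointwise. Write $x_i$ for the component in $V_i$ of a vector $x$. Since $R$ is transitive on $V_2,\ldots,V_t$, a nonzero vector of $W^{\pm}$ has $x_i\neq 0$ for all $i\geqslant 2$. Moreover,
\begin{equation}\label{constant}
(x_i,y_i)\text{ is independent of }i\geqslant 2,\text{ for all }x\in W^-\text{ and }y\in W^+.
\end{equation}
This property of the pair $(W^-,W^+)$ is preserved by $H_*$. By Lemma \ref{indep}, it therefore holds for $((W^-)^h,W^+)$ for every $h\in H_*$.

Choose nonzero $x\in W^-$ and $y\in W^+$, and let $z$ be any isometry of $V_2$. Let $h$ act as $z$ on $V_2$, as a copy of $z^{-1}$ on $V_3$, and trivially on the other summands. Then $h$ is a commutator of isometries of $V$, so $h\in H_*$. Applying \eqref{constant} to $x^h$ and to $x$ gives
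\[ (x_2^z,y_2)=(x_4,y_4)=(x_2,y_2). \]
By irreducibility the vectors $x_2^z-x_2$ span $V_2$. So $y_2=0$, a contradiction.
\end{proof}

\begin{lemma}
The group $H$ does not lie in $\C_3$ with dimension $m<m_0$ over the extension field.
\end{lemma}

\begin{proof}
Suppose that it does. The extension field $E$ then has large prime degree $b$ over $F$. Put $Q=q^b$. The isometry group $I$ over $E$ is $\GU_m(Q)$, $\Sp_m(Q)$ or $\OO_m^\varepsilon(Q)$, with $m\geqslant 3$ in the last case. The order of $H$ divides $|I|\,|\Aut(E)|/z$, where $z=q+1$ in the unitary case and $z=1$ otherwise. Let $r_0$ be a primitive prime divisor of $p^{2fb}-1$.

If $I=\GU_1(Q)$, then $H$ has a nontrivial cyclic normal Sylow $r_0$-subgroup. Since $\nu_{r_0}(k)<\nu_{r_0}(|H|)$, the unique subgroup of order $r_0$ in $H$ lies in $B$. This contradicts Lemma \ref{unique}.

If $I=\OO_4^+(Q)$, then $H^{(\infty)}=Y_1Y_2$, where each $Y_i$ has central quotient $X=\PSL_2(Q)$, and $|H|$ divides $8fb\,|X|^2$. By Dickson's list of subgroups \cite{Dickson}, a proper subgroup $K$ of $X$ either has order prime to $r_0$ or lies in a dihedral group of order $2(Q+1)/(2,Q-1)$. In the first case $3\nu_{r_0}(|X:K|)>\nu_{r_0}(|H|)$. In the second case $3\nu_p(|X:K|)\geqslant 3(fb-1)>\nu_p(|H|)$. So $|X:K|^3$ never divides $|H|$. As $|Y_i:Y_i\cap B|$ divides $k$, both $Y_i$ lie in $B$, contrary to Lemma \ref{unique}.

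In all other cases $H^{(\infty)}$ is quasisimple, with central quotient $X$ say. The number $|I|/(z|X|)$ divides $|X|$. Indeed, in the symplectic and orthogonal cases it divides $8$, and divides $4$ if $m\leqslant 5$. In the unitary case it is the product of the coprime divisors $(m,Q+1)$ and $(Q+1)/(q+1)$ of $|X|$. Also $\nu_r(|\Aut(E)|)<\nu_r(|X|)$ for all $r\in\pi(X)$. Hence $\nu_r(|H|)<3\nu_r(|X|)$ for all such $r$.

It follows that $|X:K|^3$ does not divide $|H|$ if $\pi(K)\neq\pi(X)$. If $K<X$ and $\pi(K)=\pi(X)$, the same is true by \eqref{half}, because the primitive prime divisor used there satisfies $\nu_r(|H|)=\nu_r(|X|)$. Now Lemma \ref{transitive} with $t=1$ gives a contradiction.
\end{proof}

\begin{lemma}
The group $H$ does not lie in $\C_6$.
\end{lemma}

\begin{proof}
Suppose that it does. Then $n=\ell^m$ for a prime $\ell$, and $M=H^{(\infty)}$ is an extension of an elementary abelian group $E$ of order $\ell^{2m}$ by $\Sp_{2m}(\ell)$ or, with $\ell=2$, by $\Omega^\pm_{2m}(2)$. The action on $E$ is the natural one. If $X$ is the simple quotient of $M$, then $|H|$ divides $2(\ell-1)\ell^{2m}|X|$. We claim that $|X:K|^3$ does not divide $|H|$ for any proper subgroup $K$ of $X$.

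If $m=1$, then $\ell$ is large, and the $\ell'$-part of $|H|$ divides $(\ell-1)^2(\ell+1)$. By \cite{Dickson}, either $|K|\leqslant 60$, or $|X:K|$ is divisible by one of $(\ell\pm1)/2$. The claim follows.

Let $m\geqslant 2$. Then $\nu_r(|H|)\leqslant 2\nu_r(|X|)$ for $r\neq\ell$, and
\[ \nu_\ell(|H|)\leqslant\nu_\ell(|X|)+2m+1<3\nu_\ell(|X|). \]
So we may assume that $\pi(K)=\pi(X)$. By Lemma \ref{LPS}, either $\ell=2$ or $m=2$. If $\ell=2$, the claim follows from \eqref{half}. If $m=2$, then $(\ell^2-1)/2$ divides $|X:K|$. Its cube can divide $|H|$ only if $\ell+1$ divides $16$, whereas $\ell$ is large. This proves the claim.

Since $|H:B|=k$, the claim shows that $B\cap M$ maps onto $X$. Since $|B:G_{[0,2]}|=k$, it then shows that $G_{[0,2]}\cap M$ maps onto $X$. Hence $k^2$ divides $2(\ell-1)\ell^{2m}$, and so $B\cap E\neq 1$. But $B\cap M$ acts irreducibly on $E$. Therefore $E\leqslant B$ and $M\leqslant B$, contrary to Lemma \ref{unique}.
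\end{proof}

\begin{lemma}
The group $H$ is not almost simple and absolutely irreducible.
\end{lemma}

\begin{proof}
Otherwise the socle of $H$ has large order, since $n$ is large. By Corollary \ref{AS} it is not of Lie type, so it is an alternating group of large degree. By Lemma \ref{alt} it lies in $B$, contrary to Lemma \ref{unique}.
\end{proof}

This completes the proof of Theorem \ref{large}.

\section{Proof of the main theorem}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $s\geqslant 3$. By the reduction of Giudici and Xia \cite[Corollary 1.6]{GX}, the digraph of $\Delta$ is then a direct power of a digraph that admits an almost simple, vertex-primitive, $s$-arc-transitive group. So we may assume that $G$ is almost simple, with socle $T$.

By \cite{CCGLPX}, $T$ is not alternating. By Theorem \ref{large}, $T$ is not classical of dimension at least $n_0$. If $T$ is sporadic or the Tits group, then $s\leqslant\log_2|G|$ is bounded. In all remaining cases $T$ is of Lie type, and its rank $\rho$ is at most $\max(n_0,8)$. By Lemma \ref{generate}, $T$ is transitive on $(s-1)$-arcs. So $\Delta$ is a connected orbital of $T$, and Theorem \ref{bounded} gives $s\leqslant\psi(\rho)+1$.
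\end{proof}

\begin{proof}[Proof of Corollary \ref{periodic}]
Suppose that $G$ is transitive on the given walks. Then the composite relation $\Lambda=\Delta_1\circ\cdots\circ\Delta_t$ is a single orbital, and its valency is at least $2$. Every $(c+1)$-arc of $\Lambda$ can be refined to one of the given walks. So $G$ is transitive on the $(c+1)$-arcs of $\Lambda$, contrary to Theorem \ref{main}. Transitivity on walks of length $2$ in the coprime case was noted in the introduction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Asch} M. Aschbacher, On the maximal subgroups of the finite classical groups, \textit{Invent. Math.} 76 (1984), 469--514.

\bibitem{CCGLPX} J. Chen, L. Chen, M. Giudici, J. J. Li, C. E. Praeger and B. Xia, Bounding $s$ for vertex-primitive $s$-arc-transitive digraphs of alternating and symmetric groups, \textit{Ars Math. Contemp.} 23 (2023).

\bibitem{CGP1} L. Chen, M. Giudici and C. E. Praeger, Vertex-primitive $s$-arc-transitive digraphs admitting a Suzuki or Ree group, \textit{European J. Combin.} 112 (2023).

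\bibitem{CGP2} L. Chen, M. Giudici and C. E. Praeger, Vertex-primitive $s$-arc-transitive digraphs of symplectic groups, \textit{J. Algebra} (2025).

\bibitem{CGM} A. Y. Chua, M. Giudici and L. Morgan, Coprime subdegrees of twisted wreath permutation groups, arXiv:1801.02456.

\bibitem{CLP} M. Conder, P. Lorimer and C. E. Praeger, Constructions for arc-transitive digraphs, \textit{J. Austral. Math. Soc. Ser. A} 59 (1995), 61--80.

\bibitem{Dickson} L. E. Dickson, \textit{Linear groups with an exposition of the Galois field theory}, Teubner, 1901.

\bibitem{DM} J. D. Dixon and B. Mortimer, \textit{Permutation groups}, Springer, 1996.

\bibitem{DGPS1} S. Dolfi, R. Guralnick, C. E. Praeger and P. Spiga, Coprime subdegrees for primitive permutation groups and completely reducible linear groups, \textit{Israel J. Math.} 195 (2013), 745--772.

\bibitem{DGPS2} S. Dolfi, R. Guralnick, C. E. Praeger and P. Spiga, On the maximal number of coprime subdegrees in finite primitive permutation groups, \textit{Israel J. Math.} 216 (2016), 107--147.

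\bibitem{GLX1} M. Giudici, C. H. Li and B. Xia, An infinite family of vertex-primitive $2$-arc-transitive digraphs, \textit{J. Combin. Theory Ser. B} 127 (2017), 1--13.

\bibitem{GLX2} M. Giudici, C. H. Li and B. Xia, Vertex-primitive $s$-arc-transitive digraphs of linear groups, \textit{J. Pure Appl. Algebra} 223 (2019), 5455--5483.

\bibitem{GX} M. Giudici and B. Xia, Vertex-quasiprimitive $2$-arc-transitive digraphs, \textit{Ars Math. Contemp.} 14 (2018), 67--82.

\bibitem{KL} P. Kleidman and M. Liebeck, \textit{The subgroup structure of the finite classical groups}, Cambridge University Press, 1990.

\bibitem{LP} M. J. Larsen and R. Pink, Finite subgroups of algebraic groups, \textit{J. Amer. Math. Soc.} 24 (2011), 1105--1158.

\bibitem{LPS1} M. W. Liebeck, C. E. Praeger and J. Saxl, The maximal factorizations of the finite simple groups and their automorphism groups, \textit{Mem. Amer. Math. Soc.} 86 (1990), no. 432.

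\bibitem{LPS2} M. W. Liebeck, C. E. Praeger and J. Saxl, Transitive subgroups of primitive permutation groups, \textit{J. Algebra} 234 (2000), 291--361.

\bibitem{Neumann} P. M. Neumann, Finite permutation groups, edge-coloured graphs and matrices, in \textit{Topics in group theory and computation}, Academic Press, 1977.

\bibitem{PWY} J. Pan, C. Wu and F. Yin, Vertex-primitive $s$-arc-transitive digraphs of alternating and symmetric groups, \textit{J. Algebra} 544 (2020), 75--91.

\bibitem{Praeger89} C. E. Praeger, Highly arc transitive digraphs, \textit{European J. Combin.} 10 (1989), 281--292.

\bibitem{Praeger90} C. E. Praeger, Finite primitive permutation groups: a survey, in \textit{Groups---Canberra 1989}, Lecture Notes in Math. 1456, Springer, 1990.

\bibitem{YC} F.-G. Yin and L. Chen, preprint on vertex-primitive $s$-arc-transitive digraphs of exceptional groups of Lie type.

\end{thebibliography}

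\end{document}
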